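\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\rd}{{\rr^d}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\sS}{\mathsf S}
\newcommand{\sd}{\mathsf d}
\newcommand{\sB}{\mathsf B}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\tf}{\tilde f}
\newcommand{\tv}{\tilde v}
\newcommand{\tV}{\tilde V}
\newcommand{\vs}{v_*}
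\newcommand{\tvs}{\tilde v_*}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\vip}{\vskip.13cm}

\begin{document}
\title[Wasserstein stability of the Landau equation]{Stability of the homogeneous Landau equation in every Wasserstein distance, for all hard potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In any dimension $d\geq2$ and for any potential $\gamma>0$, we prove that the flow of the spatially homogeneous Landau equation is Lipschitz for the Wasserstein distance $\cW_p$, $2\leq p<\infty$, with a constant depending neither on time nor on the solutions. At positive times it is Lipschitz from $\cW_2$ to $\cW_p$, and two solutions with the same momentum and energy approach each other at the rate of the spectral gap. The range of $p$ and the rate are optimal, and the constant cannot be $1$. We also identify what happens for $p<2$: energy which escapes to infinity along a sequence of initial data comes back at once, as a convolution with an explicit Gaussian. This gives a H\"older estimate in terms of $\cW_1$ and of the matrix of second moments.
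\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The Landau equation}
Throughout the paper, $d\geq 2$ and $\gamma>0$ are arbitrary. The spatially homogeneous Landau equation for a velocity distribution $f_t$ on $\rd$ is
\begin{equation}\label{LE}
\partial_tf_t=Q(f_t,f_t),
\end{equation}
where
\begin{gather*}
Q(g,f)=\tfrac12\diver\big[(a*g)\nabla f-(b*g)f\big]=\tfrac12\big[(a*g):\nabla^2f-(c*g)f\big],\\
a(x)=|x|^\gamma(|x|^2I-x\otimes x),\quad b(x)=-(d-1)|x|^\gamma x,\quad c(x)=-(d-1)(d+\gamma)|x|^\gamma .
\end{gather*}
The theory of the classical hard potentials, $d=3$ and $\gamma\in(0,1]$, was founded by Desvillettes and Villani \cite{dv1,dv2}. For Maxwell molecules, $\gamma=0$, the quadratic Wasserstein distance between two solutions is nonincreasing \cite{fg,cdgt}, as Tanaka \cite{t} had discovered for the Boltzmann equation. Our purpose is to determine what remains of this property when $\gamma>0$.

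\subsection{Notation}
We set $\jb v=(1+|v|^2)^{1/2}$ and $|v\wedge w|^2=|v|^2|w|^2-(v\cdot w)^2$. For a probability measure $f$ on $\rd$, we put $m_k(f)=\int|v|^kf(\dd v)$, and we write $f\in\cP_k$ if this is finite. The Wasserstein distance of order $p\in[1,\infty]$, possibly infinite, is
$$
\cW_p(f,\tf)=\inf\big\{\|V-\tV\|_{L^p}\;:\;V\sim f,\ \tV\sim\tf\big\}.
$$
For $f\in\cP_2$, we introduce the momentum, the temperature and the matrix of second moments,
$$
\bar v(f)=\int vf(\dd v),\qquad\Theta(f)=\frac1d\int|v-\bar v(f)|^2f(\dd v),\qquad\sS(f)=\int v\otimes v\,f(\dd v).
$$
The associated Maxwellian is the Gaussian law $M[f]=\cN(\bar v(f),\Theta(f)I)$. We call $f$ \emph{normalised} if $M[f]$ equals $M=\cN(0,I)$. Recall that
\begin{equation}\label{maxw}
\cW_2^2(M[f],M[\tf])=|\bar v(f)-\bar v(\tf)|^2+d\big(\Theta(f)^{1/2}-\Theta(\tf)^{1/2}\big)^2\leq\cW_2^2(f,\tf).
\end{equation}

The Dirichlet form of the equation linearised at $M$ is
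$$
\cD(u,u)=\frac14\iint a(v-\vs):\big(\nabla u(v)-\nabla u(\vs)\big)^{\otimes2}M(\dd v)M(\dd\vs),
$$
defined on $\cV=\{u\in H^1_{loc}:\int(u^2+(a*M)\nabla u\cdot\nabla u)M<\infty\}$. The \emph{spectral gap} $\lambda$ is the infimum of $\cD(u,u)$ over the $u\in\cV$ which have norm $1$ in $L^2(M)$ and are orthogonal to the collision invariants $1,v_1,\dots,v_d,|v|^2$. It is positive, see Lemma \ref{gap}.

\subsection{Weak solutions}
For $\varphi\in C^2(\rd)$, let
$$
\cL\varphi(v,\vs)=\tfrac12a(v-\vs):\nabla^2\varphi(v)+b(v-\vs)\cdot\nabla\varphi(v).
$$

\begin{defi}
A weak solution to \eqref{LE} is a weakly continuous family $(f_t)_{t>0}$ of probability measures such that $t\mapsto m_{2+\gamma}(f_t)$ is locally integrable on $(0,\infty)$ and, for all $\varphi\in C^2_b(\rd)$ and $0<s<t$,
\begin{equation}\label{wf}
\int\varphi\,\dd f_t=\int\varphi\,\dd f_s+\int_s^t\iint\cL\varphi(v,\vs)f_r(\dd\vs)f_r(\dd v)\,\dd r.
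\end{equation}
It starts from $f_0$ if $f_t\to f_0$ weakly as $t\to0$.
\end{defi}

Nothing is assumed about the energy, nor about the behaviour near $t=0$. The following by-product of our estimates shows that the usual notion of solution is nevertheless recovered.

\begin{prop}\label{wp}
Every weak solution starts from some $f_0\in\cP_2$, conserves momentum and energy, and satisfies $\int_0^1m_{2+\gamma}(f_t)\dd t<\infty$. Every $f_0\in\cP_2$ is the initial datum of exactly one weak solution.
\end{prop}

\subsection{Stability}
The closest earlier result uses the transport cost
$$
\cT_p(f,\tf)=\inf\Big\{\E\Big[(1+|V|^p+|\tV|^p)\frac{|V-\tV|^2}{1+|V-\tV|^2}\Big]\;:\;V\sim f,\ \tV\sim\tf\Big\}.
$$

\begin{thm}[Fournier \& Heydecker, Theorem 8 in \cite{fh}]\label{FH}
Let $d=3$, $\gamma\in(0,1]$ and $p>2$. For some $C=C(p,\gamma)$, any two weak solutions starting in $\cP_p$ satisfy
$$
\cT_p(f_t,\tf_t)\leq\cT_p(f_0,\tf_0)\exp\Big(C\Big[1+\sup_{[0,t]}m_p(f_s+\tf_s)\Big]\Big[1+\int_0^t(1+m_{p+\gamma}(f_s+\tf_s))\dd s\Big]\Big).
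$$
\end{thm}

Our main result holds for the usual Wasserstein distances, and its constants involve neither the time nor any moment.

\begin{thm}\label{main}
Fix $d\geq2$, $\gamma>0$ and $p\in[2,\infty)$, and let $(f_t)$, $(\tf_t)$ be any two weak solutions to \eqref{LE}.
\vip
(a) There is a constant $C$, depending only on $d,\gamma,p$, such that
\begin{equation}\label{lip}
\cW_p(f_t,\tf_t)\leq C\,\cW_p(f_0,\tf_0)\quad\hbox{for all $t\geq0$.}
\end{equation}

(b) Set $\Theta=\max\{\Theta(f_0),\Theta(\tf_0)\}$. For each $t_0>0$ there is a constant $C$, depending only on $d,\gamma,p,t_0$, such that whenever $\Theta^{\gamma/2}t\geq t_0$,
\begin{equation}\label{dec}
\cW_p(f_t,\tf_t)\leq C\Big[e^{-\lambda\Theta^{\gamma/2}t}\,\cW_2(f_0,\tf_0)+\cW_2(M[f_0],M[\tf_0])\Big].
\end{equation}
\end{thm}

The last term of \eqref{dec} is, up to a constant, the limit of the left-hand side as $t\to\infty$. The other features of the theorem cannot be improved either.

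\begin{prop}\label{opt}
Fix $d\geq2$ and $\gamma>0$.
\vip
(a) The estimate \eqref{lip} fails for $p\in[1,2)$, even among solutions with the same momentum and energy. It also fails for $p=\infty$.
\vip
(b) There is no $p\in[2,\infty)$ for which \eqref{lip} holds with $C=1$.
\vip
(c) There is a normalised solution such that $\liminf_{t\to\infty}e^{\lambda t}\cW_2(f_t,M)>0$.
\end{prop}

\subsection{Stability below the energy space}
For $p<2$, the distance $\cW_p$ does not see the energy carried by very fast particles. It turns out that these particles act on the solution only through their matrix of second moments. For a symmetric matrix $D$, we set
$$
\Sigma(D)=\frac{2(\Tr D)I-D}{2d-1}.
$$

\begin{thm}\label{layer}
Fix $d\geq2$ and $\gamma>0$.
\vip
(a) Let $(f_t)$, $(\tf_t)$ be weak solutions with $m_2(f_0),m_2(\tf_0)\leq d$, and set $\Delta=\cW_1(f_0,\tf_0)+\|\sS(f_0)-\sS(\tf_0)\|$. For some $C=C(d,\gamma)$,
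$$
\cW_2(f_t,\tf_t)\leq C\Delta^{\gamma/(16+8\gamma)}\quad\hbox{for all $t\geq\Delta^{\gamma/2}$.}
$$

(b) Let $(f^n_t)$ be weak solutions such that $f_0^n\to f_0$ weakly and $\sS(f^n_0)\to\sS(f_0)+D$. Let $(g_t)$ be the weak solution starting from $f_0*\cN(0,\Sigma(D))$. Then $\sup_{t\geq t_0}\cW_p(f^n_t,g_t)\to0$ for all $t_0>0$ and $p<\infty$.
\end{thm}

The bound $d$ in (a) is only a choice of scale. In (b), $D$ is nonnegative by Fatou's lemma. Any sequence of data with bounded energy has a subsequence of this type, so (b) describes all limits of solutions with bounded energy.

\subsection{Discussion}
Before Theorem \ref{FH}, Fournier and Guillin \cite{fg} had proved a H\"older estimate for $\cW_2$ on bounded time intervals, assuming an exponential moment. A H\"older estimate for the Landau hierarchy with compactly supported data is due to S. Guo \cite{sg}. Convergence to equilibrium in $L^1$ at the rate $\lambda$ was obtained by Carrapatoso \cite{c}. All these works assume $d=3$ and $\gamma\leq1$. Uniqueness for finite energy was left open in \cite{fh}; for the Boltzmann equation with cutoff it is due to Mischler and Wennberg \cite{mw}. For that equation, energy coming from infinity produces solutions with increasing energy \cite{lw}, whereas in Theorem \ref{layer} it only changes the initial datum.

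\vip
Theorems \ref{FH} and \ref{main} use different costs, so let us compare them. One has $\cW_2^2+\cW_p^p\leq C\cT_p$. Thus \eqref{lip} bounds $\cW_p^p(f_t,\tf_t)$ by $C\cT_p(f_0,\tf_0)$, with no exponential factor. One also has $\cT_p(f,\tf)\leq C(1+m_{2p}(f+\tf))^{1/2}\cW_4^2(f,\tf)$. Hence \eqref{dec} and Lemma \ref{mom} give, for normalised solutions and $t\geq t_0$,
$$
\cT_p(f_t,\tf_t)\leq Ce^{-2\lambda t}\cW_2^2(f_0,\tf_0)\leq Ce^{-2\lambda t}\cT_p(f_0,\tf_0).
$$

Our constants are not explicit, because compactness is used in Section \ref{sreg}. We do not expect the exponent in Theorem \ref{layer}-(a) to be sharp.

\subsection{Strategy}
We use the white noise coupling of \cite{t,f,gue,fg}. From \cite{fh} we take the idea of changing the cost so that the slowing down of fast particles produces a negative term. Instead of multiplying the cost by a weight, we use $|\Phi(v)-\Phi(\tv)|^p$ for a bi-Lipschitz map $\Phi$ which stretches large velocities, above all in the radial direction. This cost is equivalent to $|v-\tv|^p$ and is dissipated at infinity for all $\gamma$ and $p$. The only price is $\int_0^tm_{2+\gamma}(f_s)\dd s$, which the energy controls.

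\vip
For positive times, we bound $f_t-\tf_t$ pointwise by a Gaussian, using barriers as in \cite{dv1,sn}, and we bound $f_t$ from below by almost the same Gaussian. This lets us pass from $\cW_2$ to $L^2(M^{-1})$, where the classical energy method applies (see Y. Guo \cite{yg}), and then back to $\cW_p$. Theorem \ref{layer} comes from an explicit approximation of the flow for small times.

\subsection{Plan of the Paper}
Sections \ref{spre} and \ref{smom} contain preliminaries and moment estimates. In Section \ref{scoup} we state the central inequality and deduce stability on bounded time intervals, together with Proposition \ref{wp}. Section \ref{sreg} gives the pointwise bounds. Theorem \ref{main}, Theorem \ref{layer} and Proposition \ref{opt} are proved in Sections \ref{sstab}, \ref{slayer} and \ref{sopt}. The central inequality is proved in Section \ref{scent}.

\section{Preliminaries}\label{spre}

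Constants $C$ and exponents $N$ change from line to line. They depend on $d$, $\gamma$ and the parameters of the statement at hand, but never on the solutions. We set $E_\theta(v)=e^{-\theta|v|^2/2}$.

\subsection{The coefficients}
Let $J(x)$ be the matrix whose columns are the rotation fields $x_ie_j-x_je_i$, $i<j$, which also appear in \cite{gs}. With $\sigma(x)=|x|^{\gamma/2}J(x)$,
\begin{equation}\label{J}
\sigma\sigma^*=a,\qquad J(x)^*x=0,\qquad\|J(x)\|^2=(d-1)|x|^2.
\end{equation}
The function $a$ is $C^2$, while $b$ and $\sigma$ are $C^1$. If $F$ is smooth outside the origin and homogeneous of degree $\nu>0$, then
\begin{equation}\label{hom}
|F(x)-F(y)|\leq C|x-y|(|x|^{\nu-1}+|y|^{\nu-1}),
\end{equation}
as one sees by comparing $|x-y|$ with $\frac12\max\{|x|,|y|\}$.

We have $a(x)y\cdot y=|x|^\gamma|x\wedge y|^2$. If $f$ is centred and $|e|=1$, Jensen's inequality thus gives
\begin{equation}\label{ell}
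(a*f)(v)e\cdot e\geq\int|(v-\vs)\wedge e|^{2+\gamma}f(\dd\vs)\geq\Big(\int|\vs\wedge e|^2f(\dd\vs)\Big)^{1+\gamma/2}.
\end{equation}
For $\varphi(v)=\ell(|v|^2)$ and $x=v-\vs$,
\begin{equation}\label{rad}
\cL\varphi(v,\vs)=|x|^\gamma\big[(d-1)\ell'(|v|^2)(|\vs|^2-|v|^2)+2\ell''(|v|^2)|v\wedge\vs|^2\big].
\end{equation}
If $\ell'\geq0$ and $r\ell''(r)\leq k\ell'(r)$, it follows that, with $C$ depending on $k$,
\begin{equation}\label{pov}
\cL\varphi\leq\ell'(|v|^2)|x|^\gamma(C|\vs|^2-|v|^2)\leq\ell'(|v|^2)\big(C|\vs|^{2+\gamma}-C^{-1}|v|^{2+\gamma}\big).
\end{equation}

Weak solutions are preserved by translations in $v$. They are also preserved by the scaling which replaces $f_t$ by $\mu_\#f_{\mu^\gamma t}$, where $\mu_\#$ is the image under $v\mapsto\mu v$.

\subsection{The spectral gap}
We will twice use the following classical fact.
\begin{equation}\label{rig}
\hbox{If $u\in C^1$ and $a(v-\vs)(\nabla u(v)-\nabla u(\vs))\equiv0$, then $u\in\mathrm{span}\{1,v_i,|v|^2\}$.}
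\end{equation}
Indeed, $\nabla u(v)-\nabla u(\vs)$ is a multiple of $v-\vs$. The three factors attached to the sides of a nondegenerate triangle must coincide, so the factor is constant.

The next lemma is known, see \cite{dl,bm}. We include a proof covering all $d$ and $\gamma$.

\begin{lem}\label{gap}
We have $\lambda>0$, and the infimum is attained at some $\phi\in\cV$. It satisfies $\cD(\phi,u)=\lambda\int\phi uM$ for all $u\in\cV$.
\end{lem}

\begin{proof}
Expand the square in $\cD(u,u)$ and integrate the cross term by parts in $v$ and $\vs$. This gives $\cD(u,u)\geq\frac12\int(a*M)\nabla u\cdot\nabla u\,M-C\int u^2M$. By \eqref{ell}, a minimising sequence is thus bounded in $\cV\subset H^1(M)$, which embeds compactly in $L^2(M)$. So a minimiser $\phi$ exists, and the stated identity is its Euler--Lagrange equation. If $\cD(\phi,\phi)=0$, then \eqref{rig} applies to the mollifications of $\phi$. Hence $\phi$ is a collision invariant, which is absurd.
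\end{proof}

\subsection{Transport between densities}
We adapt the comparison of $\cW_2$ with a negative Sobolev norm, see Peyre \cite{pe}.

\begin{lem}\label{transp}
Let $p\geq2$ and $\theta,\theta'\in[\frac14,4]$ satisfy $p\theta-(p-1)\theta'\geq\frac14$. Let $f,\tf\in\cP_p$ have densities with $f,\tf\geq E_{\theta'}/A$ and $|f-\tf|\leq\delta E_\theta$. Then $\cW_p(f,\tf)\leq C\delta$, where $C=C(d,p,A)$.
\end{lem}

\begin{proof}
Let $h=\tf-f$ and $q=p/(p-1)$. We have $\int h=0$ and $\int|h|^pE_{\theta'}^{1-p}\leq C\delta^p$. The Gaussian Poincar\'e inequality in $L^q$ \cite{pi} therefore gives $|\int\varphi h|\leq C\delta\|\nabla\varphi\|_{L^q(E_{\theta'})}$ for $\varphi\in C_c^\infty$. By the Hahn--Banach theorem, $h=-\diver(\xi E_{\theta'})$ with $\|\xi\|_{L^p(E_{\theta'})}\leq C\delta$. The curve $\rho_s=f+sh$, $s\in[0,1]$, solves the continuity equation with velocity $\xi E_{\theta'}/\rho_s$, whose norm in $L^p(\rho_s)$ is at most $C\delta$. Such a bound controls the $\cW_p$-length of the curve \cite[Theorem 8.3.1]{ags}.
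\end{proof}

\section{Moment properties}\label{smom}

Point (b) below extends estimates of \cite{dv1} to our setting.

\begin{lem}\label{mom}
Every weak solution starts from some $f_0\in\cP_2$, conserves momentum and energy, and satisfies $\cW_2(f_t,f_0)\to0$ as $t\to0$. Assume now that $m_2(f_0)\leq d$.
\vip
(a) For all $t>0$, $\int_0^tm_{2+\gamma}(f_s)\dd s\leq C(1+t)$.
\vip
(b) For $k\geq4$ and $t>0$, $m_k(f_t)\leq C_k(1+t^{-(k-2)/\gamma})$ and $m_k(f_t)\leq\max\{m_k(f_0),C_k\}$.
\vip
(c) Any sequence of such solutions has a subsequence converging to a weak solution, in every $\cW_k$ and locally uniformly on $(0,\infty)$.
\end{lem}

\begin{proof}
{\bf Step 1.} Let $\varphi$ have a bounded Hessian, and let $\varphi_n=\varphi\chi(\cdot/n)$ for a smooth radially nonincreasing cutoff $\chi$. Then $|\cL\varphi_n|\leq C(1+|v|+|\vs|)^{2+\gamma}$. Take first $\varphi=|v|^2$, for which $\cL\varphi$ is antisymmetric by \eqref{rad}. Monotone and dominated convergence show that $m_2(f_t)$ is finite and constant on $(0,\infty)$. Then \eqref{wf} extends to all $\varphi$ with bounded Hessian, and momentum is conserved since $b$ is odd. By scaling, we assume that $m_2(f_t)\leq d$.

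\vip
{\bf Step 2.} For $\varphi=\jb v$ we have $\nabla^2\varphi\geq\jb v^{-3}I$, so that
$$
\cL\varphi\geq\tfrac{d-1}2|v-\vs|^{2+\gamma}\jb v^{-3}-(d-1)|v-\vs|^{1+\gamma}.
$$
Since $f_t(|v|^2\leq2d)\geq\frac12$, we obtain $\frac{\dd}{\dd t}\int\jb v\dd f_t\geq C^{-1}m_{2+\gamma}(f_t)-C$. As $\int\jb v\dd f_t$ is bounded, this proves (a). By (a), \eqref{wf} and tightness, $f_t$ has a weak limit $f_0\in\cP_2$, and \eqref{wf} holds with $s=0$. Step 1 now applies from time $0$. Hence $m_2(f_0)=m_2(f_t)$, and the convergence holds in $\cW_2$.

\vip
{\bf Step 3.} For $k>2$, define $\ell_n$ by $\ell_n(0)=1$ and $\ell_n'(r)=[(1+r)/(1+r/n)]^{k/2-1}$. Then $\ell_n(|v|^2)$ has a bounded Hessian, $r\ell_n''\leq k\ell_n'$, and $\ell_n'\leq C\ell_n$ uniformly in $n$. We use \eqref{pov}, (a) and Gr\"onwall's lemma, and let $n\to\infty$. This shows that if $m_k(f_s)<\infty$ for some $s\geq0$, then on $[s,\infty)$ the moment $m_k$ is locally bounded and $m_{k+\gamma}$ is locally integrable; moreover $m_k$ is right-continuous at $s$. Starting from $k=2+\gamma$ and iterating, all moments are locally bounded on $(0,\infty)$.

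We may thus use test functions of polynomial growth, and \eqref{pov} gives
$$
\frac{\dd}{\dd t}m_k\leq-C^{-1}m_{k+\gamma}+Cm_{k-2}m_{2+\gamma}.
$$
H\"older's inequality for $|v|^2f_t$ gives $m_j\leq Cm_{k+\gamma}^{(j-2)/(k+\gamma-2)}$ for $2\leq j\leq k+\gamma$. For $k\geq4$ the last term is therefore sublinear in $m_{k+\gamma}$, and $\frac{\dd}{\dd t}m_k\leq-C^{-1}m_k^{1+\gamma/(k-2)}+C$. This proves (b). Point (c) follows from (b), \eqref{wf} and the Arzel\`a--Ascoli theorem.
\end{proof}

\begin{lem}\label{ex}
Any compactly supported $f_0$ is the initial datum of a weak solution.
\end{lem}

\begin{proof}
By scaling, $m_2(f_0)\leq d$. Replace $|x|^\gamma$ by $\min\{|x|,n\}^\gamma$ in $a$, $b$ and $\sigma$. Then $b$ and $\sigma$ are Lipschitz, and Picard iteration for the nonlinear stochastic equation gives a solution $f^n$ with finite moments, as in \cite{gue} and \cite[Section 4]{fh}. It conserves energy. The first inequality of \eqref{pov} remains true with the truncated kernel. For $k=4+\gamma$, the expression
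$$
|v|^{k-2}(C|\vs|^2-|v|^2)+|\vs|^{k-2}(C|v|^2-|\vs|^2)
$$
is nonpositive unless $|v|$ and $|\vs|$ are comparable. Hence $\frac\dd{\dd t}m_k\leq Cm_km_\gamma\leq C(1+m_k)^2$, uniformly in $n$. By compactness we get a weak solution on an interval whose length depends only on a bound for $m_k(f_0)$. The proof of Lemma \ref{mom}-(b) is local in time and shows that $m_k$ stays below $\max\{m_k(f_0),C_k\}$. The construction can thus be repeated indefinitely.
\end{proof}

\section{Coupling and stability on bounded time intervals}\label{scoup}

\begin{lem}\label{sde}
Let $(f_s)$ be a weak solution, and let $t\geq0$ be such that $f_t$ has moments of all orders. Let $(\rho_s)_{s\geq t}$ be a weakly continuous family of probability measures on $\rd\times\rd$ with first marginals $f_s$. Let $W$ be an $\rr^{d(d-1)/2}$-valued white noise with covariance measure $\rho_s(\dd\vs,\dd\tvs)\dd s$, and let $V_t\sim f_t$ be independent of $W$. Then
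$$
\dd V_s=(b*f_s)(V_s)\dd s+\int\sigma(V_s-\vs)W(\dd\vs,\dd\tvs,\dd s),\qquad s\geq t,
$$
has a unique solution, and $V_s\sim f_s$ for all $s\geq t$.
\end{lem}

\begin{proof}
The coefficients are locally Lipschitz, with values in $\rd$ and $L^2(\rho_s)$. By \eqref{pov}, $|v|^2$ is a Lyapunov function, so the solution is global. It solves the martingale problem with diffusion matrix $a*f_s$ and drift $b*f_s$. This problem is well posed, because the nonnegative $C^2$ matrix $a*f_s$ has a locally Lipschitz square root \cite[Section 5.2]{sv}. Finally, $(f_s)$ solves the corresponding linear Fokker--Planck equation, whose coefficients are integrable against $f_s\,\dd s$ on bounded time intervals. The superposition principle \cite[Theorem 2.5]{tr} states that $(f_s)$ is then the family of marginals of a solution to the martingale problem.
\end{proof}

For $\psi\in C^2(\rd\times\rd)$, $x=v-\vs$ and $\tilde x=\tv-\tvs$, we set
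$$
\cA\psi(v,\tv,\vs,\tvs)=\binom{b(x)}{b(\tilde x)}\cdot\nabla\psi(v,\tv)+\frac12\binom{\sigma(x)}{\sigma(\tilde x)}\binom{\sigma(x)}{\sigma(\tilde x)}^{\!*}:\nabla^2\psi(v,\tv).
$$

\begin{lem}\label{dini}
Let $\psi\geq0$ have polynomial growth, together with its derivatives up to order $2$. For two weak solutions, let $\mathcal C(t)$ be the infimum of $\int\psi\,\dd\pi$ over the couplings $\pi$ of $f_t$ and $\tf_t$. If $t>0$ and $\pi$ is optimal at time $t$, then
$$
\limsup_{s\downarrow t}\frac{\mathcal C(s)-\mathcal C(t)}{s-t}\leq\iint\cA\psi\,\pi(\dd v,\dd\tv)\pi(\dd\vs,\dd\tvs).
$$
\end{lem}

\begin{proof}
Start from $(V_t,\tV_t)\sim\pi$ and run the equations of Lemma \ref{sde} for $f$ and $\tf$ with independent noises. The law $\rho_s$ of the resulting pair is a coupling of $f_s$ and $\tf_s$. It is continuous in $s$, and $\rho_t=\pi$. Start again from $\pi$, and drive both equations by one noise with covariance measure $\rho_s\dd s$, using $\sigma(V_s-\vs)$ in the first and $\sigma(\tV_s-\tvs)$ in the second. The new pair still has marginals $f_s$ and $\tf_s$. By It\^o's formula,
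$$
\mathcal C(s)\leq\E[\psi(V_s,\tV_s)]=\mathcal C(t)+\int_t^s\E\int\cA\psi(V_r,\tV_r,\vs,\tvs)\rho_r(\dd\vs,\dd\tvs)\,\dd r.
$$
The integrand in $r$ is continuous, since all moments are bounded.
\end{proof}

Here is the central inequality, proved in Section \ref{scent}. We use the notation
$$
z=v-\tv,\quad z_*=\vs-\tvs,\quad R=\max\{1,|v|,|\tv|\},\quad R_*=\max\{1,|\vs|,|\tvs|\}.
$$

\begin{lem}\label{cent}
For each $p\geq2$ there is a smooth map $\Phi:\rd\to\rr^{2d+1}$, with $|\Phi(v)-\Phi(\tv)|\geq|z|/C$ and $|\nabla^k\Phi|\leq C\jb v^{1-k}$ for $k=1,2,3$, such that $\psi(v,\tv)=|\Phi(v)-\Phi(\tv)|^p$ satisfies
$$
\cA\psi\leq-\frac18R^\gamma|z|^p+\Big(\frac1{16}+\frac{|\tv|^2}{16d}\Big)R_*^\gamma|z_*|^p+C\big(R_*^{2+\gamma}|z|^p+R^\gamma|z_*|^p\big).
$$
\end{lem}

\begin{prop}\label{short}
For $p\in[2,\infty)$, any two weak solutions with $m_2(f_0),m_2(\tf_0)\leq d$ satisfy $\cW_p(f_t,\tf_t)\leq e^{C(1+t)}\cW_p(f_0,\tf_0)$ for all $t\geq0$.
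\end{prop}

\begin{proof}
We use Lemma \ref{dini} with the cost $\psi$ of Lemma \ref{cent}. The function $\mathcal C$ is comparable to $\cW_p^p(f_t,\tf_t)$. It is continuous on $(0,\infty)$, because $\mathcal C^{1/p}$ is the $\cW_p$-distance between the images of $f_t$ and $\tf_t$ by $\Phi$. Since $m_2(\tf_t)\leq d$, the first two terms of Lemma \ref{cent} have a nonpositive sum after integration against $\pi\otimes\pi$. The upper right derivative of $\mathcal C$ is thus at most $C(1+m_{2+\gamma}(f_t+\tf_t))\mathcal C(t)$. By Lemma \ref{mom}-(a),
$$
\cW_p(f_t,\tf_t)\leq e^{C(1+t)}\cW_p(f_s,\tf_s)\quad\hbox{for $0<s<t$.}
$$
By Lemma \ref{mom}, we can let $s\to0$ if $p=2$, or if the data are compactly supported.

In general, take an optimal pair $(V,\tV)$ for $\cW_p(f_0,\tf_0)$, and replace it by $(0,0)$ on the event $\{|V|+|\tV|>n\}$. This increases neither the energies nor $\|V-\tV\|_{L^p}$. By the case $p=2$, the solutions given by Lemma \ref{ex} for these data converge to $f_t$ and $\tf_t$. We conclude by lower semicontinuity of $\cW_p$.
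\end{proof}

\begin{proof}[Proof of Proposition \ref{wp}]
The first assertion is part of Lemma \ref{mom}. By scaling, we may assume that $m_2(f_0)\leq d$, and uniqueness follows from Proposition \ref{short} with $p=2$. For existence, approximate $f_0$ in $\cW_2$ by compactly supported data as above. By Proposition \ref{short}, the solutions converge in $\cW_2$, locally uniformly on $[0,\infty)$. The limit starts from $f_0$, and it is a weak solution by Lemma \ref{mom}-(c).
\end{proof}

\section{Regularity and Gaussian bounds}\label{sreg}

In this section all solutions are normalised. We begin with a version of the interior parabolic estimates.

\begin{lem}\label{par}
Fix $\alpha,\tau\in(0,1)$. Let $u$ be a classical solution to $\partial_su=A:\nabla^2u+qu+F$ on $[t-\tau,t]\times\overline B(w,1)$. Assume that $A\geq I/\Lambda$ and that the $C^\alpha$ norms of $A$ and $q$ are at most $\Lambda\geq1$. Set
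$$
[u]=\sup\Big\{\int\varphi u_s\;:\;s\in[t-\tau,t],\ \varphi\in C^1_c(B(w,1)),\ |\nabla\varphi|\leq1\Big\}.
$$
Then $(|u|+|\nabla u|)(t,w)\leq C\Lambda^N([u]+\|F\|_\infty)$. If $F=0$, the same bound holds for $|\nabla^2u(t,w)|$.
\end{lem}

\begin{proof}
Use the change of variables $(s,v)\mapsto(t+r^2s,w+rA(t,w)^{1/2}v)$, where $r$ is a small multiple of a negative power of $\Lambda$. This costs powers of $\Lambda$, and reduces the problem to a unit cylinder on which the coefficients are $C^\alpha$-close to those of the heat equation.

Let $\varrho$ be the parabolic distance to the parabolic boundary, and let $S=\sup\varrho^{d+1}|u|$. The interior $L^p$ estimates \cite[Chapter IV]{lsu} and the Sobolev embedding give $\varrho^{d+2}|\nabla u|\leq C(S+\|F\|_\infty)$. Comparing $u$ with its mollification in $v$ at scale $\e\varrho$, we get
$$
S\leq C\e(S+\|F\|_\infty)+C\e^{-d-1}[u].
$$
For $\e$ small, this bounds $S$, hence $u$ and $\nabla u$. The last claim follows from the interior Schauder estimate.
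\end{proof}

\begin{lem}\label{reg}
Every normalised solution is positive and classical for $t>0$. For $t_0,k,r>0$ and $t\geq t_0$,
$$
f_t+|\nabla f_t|+|\nabla^2f_t|\leq C\jb v^{-k}\quad\hbox{on $\rd$},\qquad f_t\geq1/C\quad\hbox{on $B(0,r)$}.
$$
Moreover $\cW_2(f_t,M)\to0$ as $t\to\infty$, uniformly over normalised solutions.
\end{lem}

\begin{proof}
{\bf Step 1.} For $|e|=1$, the function $j(t)=\int|v\wedge e|^2\dd f_t$ is nonnegative and $C^1$ on $(0,\infty)$. If $j(t)=0$, then $f_t$ is carried by the line $\rr e$, and \eqref{wf} gives $j'(t)=(d-1)\iint|v-\vs|^{2+\gamma}\dd f_t\dd f_t>0$. This is impossible at a minimum, so $j>0$.

By Lemma \ref{mom}-(c) and time translation, the set $\mathcal K$ of all $f_t$, with $f$ normalised and $t\geq t_0$, is compact for $\cW_2$. With \eqref{ell}, we deduce that $a*f_t\geq I/C$ for $t\geq t_0$.

\vip
{\bf Step 2.} For $t\geq t_0$, the coefficients $a*f_t$, $b*f_t$ and $c*f_t$ are H\"older continuous in $(t,v)$, with norms at most $C\jb w^N$ on unit cylinders around $w$. In $v$, this follows from the moment bounds. In $t$, apply \eqref{wf} to the kernels mollified at scale $|t-s|^{1/2}$.

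A measure solution to a locally uniformly parabolic Fokker--Planck equation, with diffusion matrix locally Lipschitz in $v$ and locally bounded drift, has a continuous density with a locally square integrable gradient \cite[Section 6.4]{bkrs}. By Schauder theory, $f$ is then a classical solution to $\partial_tf=Q(f,f)$. It is positive by the strong maximum principle. Since $f_s(B(w,1))\leq C_k\jb w^{-k}$ for all $k$, Lemma \ref{par} gives the upper bounds. Thus $\mathcal K$ is a compact subset of $C^1_{loc}$ made of positive functions, whence the lower bound.

\vip
{\bf Step 3.} Let $\Ent(f)=\int f\log f$. Multiply the equation by $\log(1+f/\e)$, integrate by parts and let $\e\to0$. This is justified by the upper bounds and monotone convergence, and gives $\Ent(f_t)+\int_s^t\mathcal I(f_r)\dd r=\Ent(f_s)$, where
$$
\mathcal I(f)=\frac14\iint a(v-\vs):\big(\nabla\log f(v)-\nabla\log f(\vs)\big)^{\otimes2}f(v)f(\vs)\,\dd v\,\dd\vs .
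$$
The entropy is bounded and continuous on $\mathcal K$. Given solutions $f^n$ and times $t_n\to\infty$, we can thus find $s_n\in[t_0,t_n]$ with $\mathcal I(f^n_{s_n})\to0$. By Fatou's lemma and \eqref{rig}, the only limit point of $f^n_{s_n}$ in $\mathcal K$ is $M$. Hence $\Ent(f^n_{t_n})\leq\Ent(f^n_{s_n})\to\Ent(M)$. Pinsker's inequality and the moment bounds give $\cW_2(f^n_{t_n},M)\to0$.
\end{proof}

The tails are governed by
$$
\vartheta(f)=\frac1{d-1}\max_{|e|=1}\int|v\wedge e|^2f(\dd v)\in\Big[1,\frac d{d-1}\Big].
$$
This is a Lipschitz function of $\sS(f)$, and $\vartheta(M)=1$. By \eqref{wf}, $t\mapsto\sS(f_t)$ is Lipschitz on $[t_0,\infty)$, uniformly in $f$.

We write $\bar a=a*f_s$. Let $|w|\leq\sqrt d$ and $y=v-w$, and note that $(v-\vs)\wedge y=(w-\vs)\wedge y$. Since $f_s$ is centred, as $|v|\to\infty$ and uniformly in $f$ and $s\geq t_0$,
\begin{equation}\label{asy}
\begin{gathered}
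\Tr\bar a(v)=(d-1+o(1))|v|^{2+\gamma},\qquad0\leq-(c*f_s)(v)\leq C|v|^\gamma,\\
\bar a(v)y\cdot y=|v|^\gamma\Big(\int|\vs\wedge y|^2f_s(\dd\vs)+|w\wedge y|^2+o(|v|^2)\Big).
\end{gathered}
\end{equation}

\begin{lem}\label{bar}
For $\e,\tau\in(0,\frac12)$, there are $k$ and $C$ with the following property. Let $t\geq2\tau$ and $\theta\in[\frac14,1]$ be such that
\begin{equation}\label{hyp}
\theta\,\vartheta(f_s)\leq1-\e\quad\hbox{for all $s\in[t-\tau,t]$.}
\end{equation}
Let $u$ be a classical solution to $\partial_su=Q(f_s,u)+F$ on $[t-\tau,t]\times\rd$, with $|u|\leq\jb v^{-k-1}$ and $|F|\leq\jb v^{-k}E_\theta$. Then $|u_t|\leq CE_\theta$.
\end{lem}

\begin{proof}
For $\beta\in[0,\theta]$, let $\Psi_\beta=|v|^{-k}E_\beta$ and $\zeta=\beta+k|v|^{-2}$. By \eqref{asy} with $w=0$ and \eqref{hyp}, for $|v|\geq R_0$ with $R_0$ large,
$$
\bar a:\nabla^2\Psi_\beta\leq\zeta\big[(\beta+(k+2)|v|^{-2})\,\bar av\cdot v-\Tr\bar a\big]\Psi_\beta\leq-\tfrac\e2\zeta|v|^{2+\gamma}\Psi_\beta .
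$$
Choosing $k$ large, and then $R_0\geq1$, we get $Q(f_s,\Psi_\beta)\leq-(\frac\e4\beta|v|^{2+\gamma}+2|v|^\gamma)\Psi_\beta$.

Now let $\beta=\theta r^n$, where $r=(s-t+\tau)/\tau\in[0,1]$ and $n=1+2/\gamma$. Then
$$
-\frac{\partial_s\Psi_\beta}{\Psi_\beta}=\frac{n\theta}{2\tau}r^{2/\gamma}|v|^2 .
$$
If $r|v|^\gamma\geq2n/(\e\tau)$, this is at most $\frac\e4\beta|v|^{2+\gamma}$. Otherwise it is bounded by a constant, hence by $|v|^\gamma$ if $R_0$ is large. Thus $\partial_s\Psi_\beta-Q(f_s,\Psi_\beta)\geq\Psi_\beta\geq|F|$ for $|v|\geq R_0$.

For $\eta>0$ and $R_1\geq1/\eta$, the supersolution $e^{R_0^2/2}\Psi_\beta+\eta\Psi_0$ dominates $|u|$ on the parabolic boundary of $[t-\tau,t]\times\{R_0\leq|v|\leq R_1\}$. We apply the maximum principle, then let $R_1\to\infty$ and $\eta\to0$.
\end{proof}

For two normalised solutions, we set
$$
h_s=f_s-\tf_s,\qquad\|h\|_M^2=\int\frac{h^2}M,\qquad\sd_s=\min\{\cW_2(f_s,\tf_s),\|h_s\|_M\}.
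$$

\begin{prop}\label{tails}
Fix $\e,\tau\in(0,\frac12)$, and let $t\geq2\tau$ and $\theta\in[\frac14,1]$. With $C$ depending only on $d,\gamma,\e,\tau$, the following hold.
\vip
(a) If $f$ satisfies \eqref{hyp}, then $f_t+|\nabla f_t|+|\nabla^2f_t|\leq CE_\theta$.
\vip
(b) If $f$ and $\tf$ satisfy \eqref{hyp}, then $|h_t|+|\nabla h_t|\leq CE_\theta\sup_{s\in[t-\tau,t]}\sd_s$.
\vip
(c) In any case, $f_t\geq C^{-1}E_{(1+\e)/\vartheta(f_t)}$.
\end{prop}

\begin{proof}
Since $\vartheta\leq2$, \eqref{hyp} remains true when $(\theta,\e)$ is replaced by $(\theta+\e/4,\e/2)$. This margin absorbs factors $\jb v^Ne^{C|v|}$.

\vip
{\bf Step 1.} By Lemmas \ref{reg} and \ref{bar}, $f_s\leq CE_{\theta+\e/4}$ on $[t-\tau/2,t]$. Then Lemma \ref{par} gives (a).

\vip
{\bf Step 2.} We claim that for $s\geq\tau$, $k>0$ and $\varphi\in C^1_c(B(w,1))$ with $|\nabla\varphi|\leq1$,
\begin{equation}\label{weak}
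|a*h_s|+|c*h_s|\leq C\jb v^N\sd_s,\qquad\Big|\int\varphi h_s\Big|\leq C_k\jb w^{-k}\sd_s .
\end{equation}
With $\|h_s\|_M$ in place of $\sd_s$, this is the Cauchy--Schwarz inequality. For $\cW_2$, take an optimal pair $(V,\tV)$ and use the Cauchy--Schwarz inequality again. For the first bound we apply \eqref{hom}, noting that $\int|v-\vs|^{2\gamma-2}(f_s+\tf_s)(\dd\vs)\leq C\jb v^N$ because the densities are bounded and $2\gamma-2>-d$. For the second, $|\varphi(V)-\varphi(\tV)|$ is at most $|V-\tV|$, and it vanishes unless $V$ or $\tV$ lies in $B(w,1)$.

We have $\partial_sh=Q(f,h)+F$ with $F=Q(h,\tf)$. Let $\bar\sd=\sup_{[t-\tau,t]}\sd_s$. By (a) and \eqref{weak}, $|F|\leq C\bar\sd\jb v^NE_{\theta+\e/4}$ on $[t-\tau/2,t]$. By Lemma \ref{par} and \eqref{weak}, $|h|\leq C_k\bar\sd\jb v^{-k}$ on $[t-\tau/4,t]$, for all $k$. By Lemma \ref{bar}, $|h|\leq C\bar\sd E_{\theta+\e/8}$ on $[t-\tau/8,t]$. A last use of Lemma \ref{par} gives (b).

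\vip
{\bf Step 3.} Let $\vartheta=\vartheta(f_t)$, let $e$ be a maximiser in its definition, and set $w=\sqrt d\,e$ and $y=v-w$. Since $e$ is an eigenvector of the quadratic form $y\mapsto\int|\vs\wedge y|^2f_t(\dd\vs)$, with eigenvalue $(d-1)\vartheta\leq d$,
$$
\int|\vs\wedge y|^2f_t(\dd\vs)+|w\wedge y|^2\geq(d-1)\vartheta|y|^2 .
$$
Set $\beta_1=(1+\e/2)/\vartheta$. By \eqref{asy}, there are $\tau'\in(0,\tau)$ and $R_0$ such that $\beta_1\bar ay\cdot y\geq(1+\e/4)\Tr\bar a$ for $s\in[t-\tau',t]$ and $|y|\geq R_0$. For $s\in(t-\tau',t]$, let
$$
\Psi=e^{-\beta(s)(|y|^2-R_0^2)/2},\qquad\beta(s)=\beta_1+\frac1{s-t+\tau'}-\frac1{\tau'}\geq\beta_1 .
$$
For $|y|\geq R_0$, we have $\partial_s\Psi\leq C\beta^2|y|^2\Psi$, while
$$
\bar a:\nabla^2\Psi=\beta(\beta\,\bar ay\cdot y-\Tr\bar a)\Psi\geq C^{-1}\beta^2|y|^{2+\gamma}\Psi .
$$
Enlarging $R_0$, we get $\partial_s\Psi\leq\frac12\bar a:\nabla^2\Psi$. On the other hand $\partial_sf\geq\frac12\bar a:\nabla^2f$, because $c\leq0$.

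By Lemma \ref{reg}, $f_s\geq\eta$ on $\{|y|\leq R_0+1\}$ for some uniform $\eta>0$. We have $\Psi\leq1$ on $\{|y|\geq R_0\}$. Also, $\Psi\to0$ uniformly as $|y|\to\infty$, and uniformly on $\{|y|\geq R_0+1\}$ as $s\downarrow t-\tau'$. The maximum principle thus gives $f\geq\eta\Psi$ on $\{|y|\geq R_0\}$. At $s=t$, this implies (c).
\end{proof}

\section{Stability for all times}\label{sstab}

We first treat solutions with the same conserved quantities.

\begin{prop}\label{norm}
For $p\in[2,\infty)$ and $t_0>0$, any two normalised solutions satisfy $\cW_p(f_t,\tf_t)\leq Ce^{-\lambda t}\cW_2(f_0,\tf_0)$ for all $t\geq t_0$.
\end{prop}

\begin{proof}
{\bf Step 1.} Set $\|g\|_\sharp=\sup(|g|+|\nabla g|)/E_{3/4}$, and note that $\|g\|_M\leq C\|g\|_\sharp$. Let $\tau\in(0,\frac12)$ and $t\geq2\tau$, and assume that $\vartheta(f_s),\vartheta(\tf_s)\leq\frac98$ on $[t-\tau,t]$. By Proposition \ref{tails},
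\begin{equation}\label{smooth}
\|h_t\|_\sharp\leq C_\tau\sup_{[t-\tau,t]}\sd_s ,
\end{equation}
and $|\partial_th_t|\leq C_\tau\jb v^NE_{3/4}$. We write
$$
\partial_th=\big[Q(M,h)+Q(h,M)\big]+Q(f-M,h)+Q(h,\tf-M).
$$
For $u\in\cV$, the bracket tested against $u$ equals $-\cD(u,h/M)$. We integrate the other two terms by parts once and use that $\int\jb v^NE_{3/4}^2/M<\infty$. This gives
\begin{equation}\label{lin}
\Big|\int u\,\partial_th_t+\cD\Big(u,\frac{h_t}M\Big)\Big|\leq C\|\nabla u\|_{L^2(M)}\|h_t\|_\sharp\big(\|f_t-M\|_\sharp+\|\tf_t-M\|_\sharp\big).
\end{equation}

{\bf Step 2.} We show that
\begin{equation}\label{dd}
\sd_t\leq Ce^{-\lambda t}\cW_2(f_0,\tf_0)\quad\hbox{for all $t\geq0$.}
\end{equation}
By Lemma \ref{reg}, there is $T\geq2$ such that $\vartheta(f_t)\leq\frac98$ for all $t\geq T-1$ and all normalised solutions. For $t\geq T$, let $\omega(t)$ be the supremum of $\|f_t-M\|_\sharp$ over these solutions. It is nonincreasing, and it tends to $0$ by \eqref{smooth} with $\tf=M$ and Lemma \ref{reg}.

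The function $u=h_t/M$ is orthogonal to the collision invariants, and $\|\nabla u\|_{L^2(M)}\leq C\|h_t\|_\sharp$. By \eqref{lin} and \eqref{smooth} with $\tau=\frac14$, the quantity $Z(t)=e^{2\lambda t}\|h_t\|_M^2$ satisfies
$$
Z'(t)\leq C\omega(t)\sup_{[t-1,t]}Z\quad\hbox{for $t\geq T+1$.}
$$
By \eqref{smooth} and Proposition \ref{short}, $Z\leq C\cW_2^2(f_0,\tf_0)$ on $[T,T+1]$. Gr\"onwall's lemma for $\sup_{[T,t]}Z$ gives
$$
Z(t)\leq C\cW_2^2(f_0,\tf_0)\exp\Big(C\int_T^t\omega(s)\dd s\Big).
$$
Take first $\tf=M$. As $\omega\to0$, we get $\|f_t-M\|_M\leq Ce^{-\lambda t/2}$, so that $\omega$ is integrable by \eqref{smooth}. Returning to a general $\tf$, we obtain \eqref{dd} for $t\geq T$. For $t\leq T$, it follows from Proposition \ref{short}.

\vip
{\bf Step 3.} Let $t\geq t_0$, $\e=1/(12p)$ and $\beta=1/\vartheta(f_t)\in[\frac12,1]$. If $|\vartheta(f_t)-\vartheta(\tf_t)|\geq\e$, then $\sd_t\geq1/C$. The moment bounds give $\cW_p(f_t,\tf_t)\leq C\leq C\sd_t$, and \eqref{dd} concludes.

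Otherwise, there is $\tau=\tau(\e,t_0)\leq t_0/2$ such that $\vartheta(f_s)$ and $\vartheta(\tf_s)$ stay within $2\e$ of $\vartheta(f_t)$ on $[t-\tau,t]$. Set $\theta=(1-3\e)\beta$ and $\theta'=(1+3\e)\beta$. Proposition \ref{tails} and \eqref{dd} give
$$
|h_t|\leq Ce^{-\lambda t}\cW_2(f_0,\tf_0)E_\theta,\qquad f_t,\tf_t\geq C^{-1}E_{\theta'} .
$$
Since $p\theta-(p-1)\theta'\geq\beta(1-6p\e)\geq\frac14$, Lemma \ref{transp} applies.
\end{proof}

To compare different temperatures, we use the scaling of the equation, in the manner of B\'enilan and Crandall \cite{bc}.

\begin{proof}[Proof of Theorem \ref{main}]
Centring both solutions changes $\cW_p(f_t,\tf_t)$ by at most $|\bar v(f_0)-\bar v(\tf_0)|$, which is controlled by \eqref{maxw}. If $\Theta=0$, both solutions are constant Dirac masses. By scaling and symmetry, we may therefore assume that $f$ is normalised and that $\tf$ is centred, with temperature $\mu^2\leq1$. Then $\cW_2(M[f_0],M[\tf_0])=\sqrt d(1-\mu)$.

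We prove (b). If $\mu\leq\frac12$, it follows from Lemma \ref{mom}-(b). Otherwise, $\tf_t=\mu_\#g_{\mu^\gamma t}$ for a normalised solution $g$, and
$$
\cW_p(f_t,\tf_t)\leq\cW_p(f_t,g_t)+\cW_p(g_t,g_{\mu^\gamma t})+\cW_p(g_{\mu^\gamma t},\mu_\#g_{\mu^\gamma t}).
$$
We have $\cW_2(g_0,\tf_0)\leq\sqrt d(1-\mu)\leq\cW_2(f_0,\tf_0)$. So the first term is at most $Ce^{-\lambda t}\cW_2(f_0,\tf_0)$ by Proposition \ref{norm}. The third is at most $C(1-\mu)$ by the moment bounds.

For the second, set $s_0=2^{-\gamma-1}t_0$. For $\nu\in[\frac12,1]$, Proposition \ref{short} gives $\cW_2(g_{s_0},\nu_\#g_{\nu^\gamma s_0})\leq C(1-\nu)$. Hence $\cW_2(g_{s_0},g_{s_0-r})\leq Cr$ for small $r>0$. Proposition \ref{norm}, applied to two time translates of $g$, then gives $\cW_p(g_s,g_{s-r})\leq Cre^{-\lambda s}$ for $s\geq2s_0$. Summing over a fine subdivision of $[\mu^\gamma t,t]$,
$$
\cW_p(g_t,g_{\mu^\gamma t})\leq C(1-\mu^\gamma)\,t\,e^{-\lambda2^{-\gamma}t}\leq C(1-\mu).
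$$
This proves (b). Point (a) follows from Proposition \ref{short} for $t\leq1$, and from (b) and \eqref{maxw} for $t\geq1$.
\end{proof}

\section{The initial layer}\label{slayer}

A fast particle behaves as if all the others were at rest. We thus consider
\begin{equation}\label{Y}
\dd Y_t=b(Y_t)\dd t+\sigma(Y_t)\dd B_t,
\end{equation}
where $B$ is a Brownian motion, and we write $P_tf$ for the law of $Y_t$ when $Y_0\sim f\in\cP_2$. By \eqref{J}, $\dd|Y_t|^2=-(d-1)|Y_t|^{2+\gamma}\dd t$. Hence
\begin{equation}\label{Yb}
|Y_t|\leq\min\{|Y_0|,Ct^{-1/\gamma}\},\qquad\int_0^\infty|Y_t|^{2+\gamma}\dd t\leq|Y_0|^2 .
\end{equation}
In this section, $\psi$ is the cost of Lemma \ref{cent} with $p=2$. It satisfies
\begin{equation}\label{A0}
\cA\psi(v,\tv,0,0)\leq-\tfrac18R^\gamma|z|^2+C|z|^2 .
\end{equation}
For $\tau\leq1$, two solutions to \eqref{Y} driven by the same $B$ from points $v,\tv$ therefore satisfy $\E|Y_\tau-\tilde Y_\tau|^2\leq C\min\{|z|^2,\tau^{-2/\gamma}\}$. Consequently,
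\begin{equation}\label{Pc}
\cW_2^2(P_\tau f,P_\tau\tf)\leq C\tau^{-1/\gamma}\cW_1(f,\tf).
\end{equation}
The drift of $Y\otimes Y$ is $|Y|^\gamma(|Y|^2I-(2d-1)Y\otimes Y)$, and the image of this matrix by $\Sigma$ is $-a(Y)$. Thus
\begin{equation}\label{Gam}
\Gamma_\tau(f):=\int_0^\tau\E[a(Y_t)]\dd t=\Sigma\big(\sS(f)-\sS(P_\tau f)\big).
\end{equation}
We also recall that, for nonnegative matrices,
\begin{equation}\label{gau}
\cW_2(\cN(0,A),\cN(0,A'))\leq\|A^{1/2}-A'^{1/2}\|\leq C\|A-A'\|^{1/2}.
\end{equation}

\begin{prop}\label{appr}
For any weak solution with $m_2(f_0)\leq d$ and any $\tau\in(0,1]$,
$$
\cW_2\big(f_\tau,\,P_\tau f_0*\cN(0,\Gamma_\tau(f_0))\big)\leq C\tau^{1/(8+4\gamma)} .
$$
\end{prop}

\begin{proof}
The left-hand side is continuous in $f_0$ for $\cW_2$, so we may assume that $f_0$ is compactly supported. We write $m_k=m_k(f_t)$.

\vip
{\bf Step 1.} Let $V_t\sim f_t$ be given by Lemma \ref{sde}, with a noise $W(\dd\vs,\dd t)$ of covariance measure $f_t(\dd\vs)\dd t$. Set $\bar\sigma_t=\int\sigma\,\dd f_t$, so that $\|\bar\sigma_t\|^2\leq Cm_\gamma$. Define
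$$
B_t=W(\rd\times[0,t]),\qquad G_t=-\int_0^t\int(\sigma(\vs)-\bar\sigma_s)W(\dd\vs,\dd s).
$$
These Gaussian processes are uncorrelated, hence independent. The covariance of $G_t$ is $\int_0^t(\E[a(V_s)]-\bar\sigma_s\bar\sigma_s^*)\dd s$. By Lemma \ref{mom}-(a), all the moments of $G_t$ are bounded on $[0,1]$.

Let $Y$ solve \eqref{Y} with this $B$ and $Y_0=V_0$, so that $Y$ is independent of $G$. Set
$$
U=V-G,\qquad X=1+|U|+|Y|+|G|,\qquad\kappa_t=\E[X_t^{2+\gamma}].
$$
By Lemma \ref{mom} and \eqref{Yb}, $\E[X_t^2]\leq C$ on $[0,1]$ and $\int_0^1\kappa_t\dd t\leq C$.

\vip
{\bf Step 2.} We have $\dd U=(b(U)+\beta)\dd t+\int(\sigma(U)+g(\vs))W(\dd\vs,\dd t)$, where
\begin{align*}
\beta&=(b*f_t)(V)-b(U),\\
g(\vs)&=[\sigma(V-\vs)-\sigma(V)+\sigma(\vs)]+[\sigma(V)-\sigma(U)]-\bar\sigma_t .
\end{align*}
As $\sigma$ is odd, \eqref{hom} bounds the first bracket by $C(|V|^{\gamma/2}|\vs|+|V||\vs|^{\gamma/2})$. Using \eqref{hom} again,
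$$
|\beta|\leq C(X^\gamma\jb G+m_{1+\gamma}),\qquad\bar g^2:=\int\|g\|^2\dd f_t\leq C\big(X^\gamma\jb G^2+m_\gamma\jb V^2\big).
$$
At the point $(U,Y)$, we have $|\nabla_v\psi|\leq CX$, $|\nabla_v\nabla_{\tv}\psi|\leq C$ and $|\nabla_v^2\psi|\leq CX/\jb U$. The drift of $\psi(U,Y)$ therefore exceeds $\cA\psi(U,Y,0,0)$ by at most
\begin{multline*}
C\Big[X|\beta|+X^{1+\gamma/2}\bar g+\frac X{\jb U}\bar g^2\Big]\\
\leq C\Big[X^{1+\gamma}\jb G^2+m_{1+\gamma}X+m_\gamma^{1/2}X^{2+\gamma/2}+m_\gamma(X^2+|G|^4)\Big].
\end{multline*}
We have $m_j\leq\kappa_t^{j/(2+\gamma)}$ for $j\leq2+\gamma$, and $\E[X^{2+\gamma/2}]\leq C\kappa_t^{1/2}$. By H\"older's inequality, the last line has expectation at most $C\kappa_t^{(1+\gamma)/(2+\gamma)}$, whose integral over $[0,\tau]$ is at most $C\tau^{1/(2+\gamma)}$. Since $U_0=Y_0$, It\^o's formula and \eqref{A0} give
\begin{equation}\label{UY}
\E|U_\tau-Y_\tau|^2+\int_0^\tau\E\big[(|U_t|+|Y_t|)^\gamma|U_t-Y_t|^2\big]\dd t\leq C\tau^{1/(2+\gamma)} .
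\end{equation}

{\bf Step 3.} By \eqref{hom}, the covariance of $G_\tau$ differs from $\Gamma_\tau(f_0)$ by at most
$$
C\int_0^\tau\Big(m_\gamma+\E[X^{1+\gamma}|G|]+\E\big[(|U|+|Y|)^{1+\gamma}|U-Y|\big]\Big)\dd t\leq C\tau^{1/(4+2\gamma)},
$$
where we used \eqref{UY} and the Cauchy--Schwarz inequality. Finally, $V_\tau=(Y_\tau+G_\tau)+(U_\tau-Y_\tau)$, with $Y_\tau$ and $G_\tau$ independent. We conclude by \eqref{UY} and \eqref{gau}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{layer}]
For (a), we may assume that $0<\Delta\leq1$, and we set $\tau=\Delta^{\gamma/2}$. By \eqref{Pc}, $\cW_2(P_\tau f_0,P_\tau\tf_0)\leq C\Delta^{1/4}$. By \eqref{Gam}, it follows that $\|\Gamma_\tau(f_0)-\Gamma_\tau(\tf_0)\|\leq C\Delta^{1/4}$. Proposition \ref{appr} and \eqref{gau} give
$$
\cW_2(f_\tau,\tf_\tau)\leq C\big(\Delta^{1/8}+\Delta^{\gamma/(16+8\gamma)}\big).
$$
Theorem \ref{main}-(a) extends this bound to all $t\geq\tau$.

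For (b), we may assume by scaling that $m_2(f^n_0)\leq d$. Then $\cW_1(f^n_0,f_0)\to0$. For fixed $\tau$, \eqref{Pc} and \eqref{Gam} show that $P_\tau f_0^n\to P_\tau f_0$ in $\cW_2$ and $\Gamma_\tau(f^n_0)\to\Gamma_\tau(f_0)+\Sigma(D)$. By Theorem \ref{main}-(a) and Proposition \ref{appr}, for $\tau\leq\min\{t_0,1\}$,
\begin{multline*}
\limsup_n\sup_{t\geq t_0}\cW_2(f^n_t,g_t)\\
\leq C\tau^{1/(8+4\gamma)}+C\cW_2\big(P_\tau f_0*\cN(0,\Gamma_\tau(f_0)+\Sigma(D)),\,g_\tau\big).
\end{multline*}
As $\tau\to0$, we have $P_\tau f_0\to f_0$ and $g_\tau\to g_0$ in $\cW_2$, and $\Gamma_\tau(f_0)\to0$. So the right-hand side tends to $0$. The moment bounds upgrade the convergence to every $\cW_p$.
\end{proof}

\section{Optimality}\label{sopt}

\begin{proof}[Proof of Proposition \ref{opt}]
{\bf Step 1.} For $i=1,2$, consider
$$
f_0^{n,i}=(1-n^{-2})\delta_0+\tfrac12n^{-2}(\delta_{ne_i}+\delta_{-ne_i}).
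$$
These data are centred and have energy $1$, and $\cW_p(f_0^{n,1},f_0^{n,2})\to0$ if $p<2$. By Theorem \ref{layer}-(b), the solutions converge to those starting from the two distinct Gaussians $\cN(0,\Sigma(e_i\otimes e_i))$. The limits differ for small $t>0$, so \eqref{lip} fails.

\vip
{\bf Step 2.} Let $f_0$ be uniform on the sphere of radius $\sqrt d$, and let $\tf_t=\mu_\#f_{\mu^\gamma t}$ with $\mu=\frac12$. Then $\cW_p(f_0,\tf_0)=\sqrt d/2$ for all $p\in[2,\infty]$. For finite $p$, $\cW_p(f_t,\tf_t)\to\frac12m_p(M)^{1/p}$ as $t\to\infty$. This limit is unbounded in $p$, so \eqref{lip} fails for $p=\infty$.

Next, $\cW_p(f_t,\tf_t)\geq\cW_2(f_t,\tf_t)\geq\sqrt d/2$. By the equality case of the Cauchy--Schwarz inequality, the last bound is strict unless $\tf_t=\mu_\#f_t$, that is, unless $f_{\mu^\gamma t}=f_t$. If this held for all $t$, iterating would give $f_t=f_0$, contradicting $f_t\to M$. This proves (b).

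\vip
{\bf Step 3.} Let $\phi$ be as in Lemma \ref{gap}. Choose $u_0\in C_c^\infty$, orthogonal in $L^2(M)$ to the collision invariants, with $\int\phi u_0M=1$. For small $\eta>0$, let $f^\eta$ be the normalised solution starting from $(1+\eta u_0)M$, and let $h^\eta=(f^\eta-M)/\eta$. By Lemma \ref{transp} and Theorem \ref{main}-(a), $\cW_2(f^\eta_t,M)\leq C_1\eta$ for all $t\geq0$. In particular, $\vartheta(f^\eta_t)\leq\frac98$ at all times.

By \eqref{smooth}, \eqref{dd} and \eqref{lin} with $u=\phi$, for any $t_0>0$ and $t\geq t_0$,
\begin{equation}\label{mode}
\|h_t^\eta\|_\sharp\leq C_{t_0}e^{-\lambda t},\qquad\Big|e^{\lambda t}\int\phi h^\eta_t-e^{\lambda t_0}\int\phi h^\eta_{t_0}\Big|\leq C_{t_0}\eta .
\end{equation}
Along a subsequence $\eta\to0$, $h^\eta_{t_0}$ thus converges for $\|\cdot\|_M$ to some $h^0$. Using optimal couplings of $f^\eta_{t_0}$ and $M$, we get $|\int\varphi h^0|\leq C_1\|\nabla\varphi\|_{L^2(M)}$ for $\varphi\in C_c^\infty$, and then for $\varphi\in H^1(M)$ by density.

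Fix $\varphi\in C_c^\infty$, independent of $t_0$, such that $C_1\|\nabla(\phi-\varphi)\|_{L^2(M)}\leq\frac14$ and $\int\varphi u_0M\geq\frac34$. The gradient of $\cL\varphi$ has polynomial growth, and the moments of $f^\eta_t$ are uniformly bounded. So \eqref{wf} gives $|\int\varphi(h^\eta_{t_0}-h^\eta_0)|\leq C_\varphi t_0$. Choosing $t_0$ small, we find $\int\phi h^0\geq\frac14$.

By \eqref{mode}, for some small $\eta$ we have $\int\phi h^\eta_t\geq\frac18e^{-\lambda t}$ for all $t\geq t_0$. On the other hand, \eqref{smooth} and Theorem \ref{main}-(a) give $\eta\int\phi h^\eta_t\leq C\cW_2(f^\eta_{t-1},M)$ for $t\geq2$. This proves (c).
\end{proof}

\section{Proof of the central inequality}\label{scent}

\begin{proof}[Proof of Lemma \ref{cent}]
Fix a smooth $\chi:\rd\to[0,1]$, equal to $0$ on $B(0,1)$ and to $1$ outside $B(0,2)$. For $K\geq1$, $\eta\in(0,1)$ and $L\geq1$, to be chosen in this order, set
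$$
\Phi(v)=\Big(\eta v,\ \chi(v/L)\sqrt{1-\eta^2}\,v,\ \chi(v/L)K|v|\Big).
$$
Let $\Phi_0$ be the same map with $\chi$ replaced by $1$. We have $|\Phi(v)-\Phi(\tv)|\geq\eta|z|$. Writing $C_K$ for constants which do not depend on $\eta$ and $L$,
\begin{equation}\label{Phi}
|\nabla\Phi(v)|\leq C_K(\eta+\mathbf 1_{\{|v|\geq L\}}),\qquad|\nabla^k\Phi(v)|\leq C_K\jb v^{1-k}\quad(k=1,2,3).
\end{equation}
Let $\sB(v,\vs)=\cL\Phi(v,\vs)$ and $\sG(v,\vs)=\nabla\Phi(v)\sigma(v-\vs)$. By the chain rule, $\cA\psi=\sH(y,\beta,g)$, where
$$
y=\Phi(v)-\Phi(\tv),\qquad\beta=\sB(v,\vs)-\sB(\tv,\tvs),\qquad g=\sG(v,\vs)-\sG(\tv,\tvs),
$$
and
$$
\sH(y,\beta,g)=\frac p2|y|^{p-2}\big(2y\cdot\beta+\|g\|^2\big)+\frac{p(p-2)}2|y|^{p-4}|g^*y|^2 .
$$
The function $\sH$ is continuous, and $\sH(sy,s\mu^2\beta,s\mu g)=s^p\mu^2\sH(y,\beta,g)$ for $s,\mu>0$.

\vip
{\bf Step 1.} We first replace $\Phi$ by $\Phi_0$ and take $\vs=\tvs=0$. The corresponding coefficients are the $C^1$ functions
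\begin{align*}
\sB_0(v)&=\big(\eta b(v),\ \sqrt{1-\eta^2}\,b(v),\ -\tfrac{d-1}2K|v|^{1+\gamma}\big),\\
\sG_0(v)&=\big(\eta\sigma(v),\ \sqrt{1-\eta^2}\,\sigma(v),\ 0\big).
\end{align*}
Let $y_0,\beta_0,g_0$ be the increments of $\Phi_0,\sB_0,\sG_0$ between $\tv$ and $v$. By symmetry, we assume in this step that $r=|v|\geq|\tv|$, and we set $\rho=|v|-|\tv|$. Then $|y_0|^2=|z|^2+K^2\rho^2$.

For $\nu>0$, we have $|\,|v|^\nu v-|\tv|^\nu\tv-r^\nu z|\leq\max\{\nu,1\}r^\nu\rho$. Therefore
$$
b(v)-b(\tv)=-(d-1)r^\gamma(z+O(\rho)),\qquad\sigma(v)-\sigma(\tv)=r^{\gamma/2}(J(z)+O(\rho)),
$$
with constants depending only on $d$ and $\gamma$. Moreover $\rho(|v|^{1+\gamma}-|\tv|^{1+\gamma})\geq r^\gamma\rho^2$, and $\rho\leq|z|$. Using \eqref{J}, we get
$$
2y_0\cdot\beta_0+\|g_0\|^2\leq-(d-1)r^\gamma|y_0|^2+Cr^\gamma\rho|z|,\qquad|g_0^*y_0|\leq Cr^{\gamma/2}\rho|z| .
$$
Since $\rho|z|\leq|y_0|^2/K$, we can fix $K=K(d,\gamma,p)$ so large that, for all $\eta$,
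\begin{equation}\label{model}
\sH(y_0,\beta_0,g_0)\leq-\tfrac12r^\gamma|y_0|^p\leq-\tfrac12r^\gamma|z|^p .
\end{equation}

{\bf Step 2.} Let $\beta_1=\sB(v,\vs)-\sB(\tv,\vs)$ and $g_1=\sG(v,\vs)-\sG(\tv,\vs)$. We show that, with $C$ depending on $\eta$ and $L$,
\begin{equation}\label{one}
\sH(y,\beta_1,g_1)\leq-\tfrac14R^\gamma|z|^p+CR_*^{2+\gamma}|z|^p .
\end{equation}
By \eqref{Phi}, $|\nabla_v\sB|\leq C_K(\jb v^\gamma+\jb\vs^{2+\gamma})$ and $|\nabla_v\sG|\leq C_K(\jb v^{\gamma/2}+\jb\vs^{1+\gamma/2})$. Hence
\begin{equation}\label{crude}
|y|\leq C_K|z|,\quad|\beta_1|\leq C_K(R^\gamma+R_*^{2+\gamma})|z|,\quad\|g_1\|^2\leq C_K(R^\gamma+R_*^{2+\gamma})|z|^2 .
\end{equation}
Furthermore, for every $\e>0$,
\begin{align*}
|\nabla_v\sB(v,\vs)-\nabla\sB_0(v)|&\leq\e\jb v^\gamma+C_\e\jb\vs^{2+\gamma},\\
|\nabla_v\sG(v,\vs)-\nabla\sG_0(v)|&\leq\e\jb v^{\gamma/2}+C_\e\jb\vs^{1+\gamma/2}.
\end{align*}
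Indeed, take $\Lambda>2L$ large. Where $|v|\geq\Lambda\jb\vs$, the map $\Phi$ coincides with $\Phi_0$. There, $\nabla_v\sB$ and $\nabla_v\sG$ are smooth and homogeneous in $(v,\vs)$, of degrees $\gamma$ and $\gamma/2$. The two differences are thus at most $C|v|^\gamma/\Lambda$ and $C|v|^{\gamma/2}/\Lambda$. Where $|v|\leq\Lambda\jb\vs$, the crude bounds suffice.

Also, $\Phi-\Phi_0$ is Lipschitz with compact support, so that $|y-y_0|\leq C|z|/R$. Integrating the gradient bounds along the segment $[\tv,v]$, we see that the triples
$$
\frac1{|z|}\Big(y,\frac{\beta_1}{R^\gamma},\frac{g_1}{R^{\gamma/2}}\Big)\qquad\hbox{and}\qquad\frac1{|z|}\Big(y_0,\frac{\beta_0}{R^\gamma},\frac{g_0}{R^{\gamma/2}}\Big)
$$
become uniformly close as $R_*^{2+\gamma}/R^\gamma\to0$. The second triple is bounded, and $R=\max\{|v|,|\tv|\}$ in this regime. By \eqref{model} and the uniform continuity of $\sH$ on bounded sets, there is $\e_0>0$ such that $\sH(y,\beta_1,g_1)\leq-\frac14R^\gamma|z|^p$ whenever $R_*^{2+\gamma}\leq\e_0R^\gamma$. In the opposite case, \eqref{one} follows from \eqref{crude}.

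\vip
{\bf Step 3.} It remains to account for $\beta_2=\sB(\tv,\vs)-\sB(\tv,\tvs)$ and $g_2=\sG(\tv,\vs)-\sG(\tv,\tvs)$. By \eqref{Phi} and \eqref{hom},
$$
|\beta_2|\leq C_K(R^\gamma+R_*^{1+\gamma})|z_*|,\qquad\|g_2\|^2\leq C_K(\eta^2+\mathbf 1_{\{|\tv|\geq L\}})(R^\gamma+R_*^\gamma)|z_*|^2 .
$$
From the definition of $\sH$, and then from \eqref{crude},
\begin{align*}
\cA\psi-\sH(y,\beta_1,g_1)&\leq C_K|z|^{p-2}\big(|z||\beta_2|+\|g_1\|\|g_2\|+\|g_2\|^2\big)\\
&\leq\tfrac1{24}(R^\gamma+R_*^{2+\gamma})|z|^p+C_K|z|^{p-1}|\beta_2|+C_K|z|^{p-2}\|g_2\|^2 .
\end{align*}
Young's inequality gives
$$
C_K|z|^{p-1}|\beta_2|\leq\tfrac1{24}R^\gamma|z|^p+\tfrac1{32}R_*^\gamma|z_*|^p+C\big(R^\gamma|z_*|^p+R_*^{\gamma+p/(p-1)}|z|^p\big),
$$
and $p/(p-1)\leq2$ because $p\geq2$. In the same way,
\begin{multline*}
C_K|z|^{p-2}\|g_2\|^2\leq\tfrac1{24}R^\gamma|z|^p+C_K'\Big(\eta^2+\frac{|\tv|^2}{L^2}\Big)R_*^\gamma|z_*|^p\\
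+C\big(R^\gamma|z_*|^p+R_*^\gamma|z|^p\big),
\end{multline*}
where $C_K'$ does not depend on $\eta$ and $L$. We finally choose $\eta$ and $L$ such that $C_K'\eta^2\leq\frac1{32}$ and $C_K'/L^2\leq\frac1{16d}$. Adding these bounds to \eqref{one} proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ags} {\sc Ambrosio, L., Gigli, N. and Savar\'e, G.}
\newblock {\em Gradient flows in metric spaces and in the space of probability measures.} Second edition, Birkh\"auser, 2008.

\bibitem{bm} {\sc Baranger, C. and Mouhot, C.}
\newblock Explicit spectral gap estimates for the linearized Boltzmann and Landau operators with hard potentials.
\newblock {\em Rev. Mat. Iberoam.} 21 (2005), 819--841.

\bibitem{bc} {\sc B\'enilan, P. and Crandall, M.G.}
\newblock Regularizing effects of homogeneous evolution equations.
\newblock {\em Contributions to analysis and geometry}, Johns Hopkins Univ. Press, 1981, 23--39.

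\bibitem{bkrs} {\sc Bogachev, V.I., Krylov, N.V., R\"ockner, M. and Shaposhnikov, S.V.}
\newblock {\em Fokker--Planck--Kolmogorov equations.} American Mathematical Society, 2015.

\bibitem{cdgt} {\sc Caja-Lopez, F.-U., Delgadino, M.G., Gualdani, M.-P. and Taskovic, M.}
\newblock Contractivity of Wasserstein distance and exponential decay for the Landau equation with Maxwellian molecules.
\newblock arXiv:2504.13802.

\bibitem{c} {\sc Carrapatoso, K.}
\newblock Exponential convergence to equilibrium for the homogeneous Landau equation with hard potentials.
\newblock {\em Bull. Sci. Math.} 139 (2015), 777--805.

\bibitem{dl} {\sc Degond, P. and Lemou, M.}
\newblock Dispersion relations for the linearized Fokker--Planck equation.
\newblock {\em Arch. Rational Mech. Anal.} 138 (1997), 137--167.

\bibitem{dv1} {\sc Desvillettes, L. and Villani, C.}
\newblock On the spatially homogeneous Landau equation for hard potentials, Part I.
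\newblock {\em Comm. Partial Differential Equations} 25 (2000), 179--259.

\bibitem{dv2} {\sc Desvillettes, L. and Villani, C.}
\newblock On the spatially homogeneous Landau equation for hard potentials, Part II.
\newblock {\em Comm. Partial Differential Equations} 25 (2000), 261--298.

\bibitem{fg} {\sc Fournier, N. and Guillin, A.}
\newblock From a Kac-like particle system to the Landau equation for hard potentials and Maxwell molecules.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er.} 50 (2017), 157--199.

\bibitem{fh} {\sc Fournier, N. and Heydecker, D.}
\newblock Stability, well-posedness and regularity of the homogeneous Landau equation for hard potentials.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 38 (2021), 1961--1987; arXiv:2009.12940.

\bibitem{f} {\sc Funaki, T.}
\newblock The diffusion approximation of the spatially homogeneous Boltzmann equation.
\newblock {\em Duke Math. J.} 52 (1985), 1--23.

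\bibitem{gue} {\sc Gu\'erin, H.}
\newblock Solving Landau equation for some soft potentials through a probabilistic approach.
\newblock {\em Ann. Appl. Probab.} 13 (2003), 515--539.

\bibitem{gs} {\sc Guillen, N. and Silvestre, L.}
\newblock The Landau equation does not blow up.
\newblock {\em Acta Math.} 234 (2025), 315--375.

\bibitem{sg} {\sc Guo, S.}
\newblock From Kac particles to the Landau equation with hard potentials: BBGKY hierarchy method.
\newblock arXiv:2508.10697.

\bibitem{yg} {\sc Guo, Y.}
\newblock The Landau equation in a periodic box.
\newblock {\em Comm. Math. Phys.} 231 (2002), 391--434.

\bibitem{lsu} {\sc Ladyzhenskaya, O.A., Solonnikov, V.A. and Ural'tseva, N.N.}
\newblock {\em Linear and quasilinear equations of parabolic type.} American Mathematical Society, 1968.

\bibitem{lw} {\sc Lu, X. and Wennberg, B.}
\newblock Solutions with increasing energy for the spatially homogeneous Boltzmann equation.
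\newblock {\em Nonlinear Anal. Real World Appl.} 3 (2002), 243--258.

\bibitem{mw} {\sc Mischler, S. and Wennberg, B.}
\newblock On the spatially homogeneous Boltzmann equation.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 16 (1999), 467--501.

\bibitem{pe} {\sc Peyre, R.}
\newblock Comparison between $W_2$ distance and $\dot H^{-1}$ norm, and localization of Wasserstein distance.
\newblock {\em ESAIM Control Optim. Calc. Var.} 24 (2018), 1489--1501.

\bibitem{pi} {\sc Pisier, G.}
\newblock Probabilistic methods in the geometry of Banach spaces.
\newblock {\em Lecture Notes in Math.} 1206, Springer, 1986, 167--241.

\bibitem{sn} {\sc Snelson, S.}
\newblock Gaussian bounds for the inhomogeneous Landau equation with hard potentials.
\newblock {\em SIAM J. Math. Anal.} 52 (2020), 2081--2097.

\bibitem{sv} {\sc Stroock, D.W. and Varadhan, S.R.S.}
\newblock {\em Multidimensional diffusion processes.} Springer, 1979.

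\bibitem{t} {\sc Tanaka, H.}
\newblock Probabilistic treatment of the Boltzmann equation of Maxwellian molecules.
\newblock {\em Z. Wahrsch. Verw. Gebiete} 46 (1978), 67--105.

\bibitem{tr} {\sc Trevisan, D.}
\newblock Well-posedness of multidimensional diffusion processes with weakly differentiable coefficients.
\newblock {\em Electron. J. Probab.} 21 (2016), no. 22.

\end{thebibliography}
\end{document}
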